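\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\setlist[enumerate]{label=$(\roman*)$}

\newcommand{\R}{\mathbb R}
\newcommand{\Rnn}{\mathbb R_{\geqslant 0}}
\newcommand{\omin}{\mathbin{\underline{\otimes}}}
\newcommand{\omax}{\mathbin{\overline{\otimes}}}
\newcommand{\Pos}{\mathrm{Pos}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Li}{\mathcal L}

\title{\textsc{Universal Cones}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a general probabilistic theory a system is a convex cone, and a composite system is one of many possible tensor products. We call a cone universal if copies of it can simulate every finite-dimensional cone, using only separable states, separable effects and postselection. Such a simulation works for every choice of tensor product. We prove that the cone over a square is universal, and deduce that universal cones form an open and dense set in every dimension at least three. In dimension three we obtain a complete classification: exactly two cones fail to be universal, the classical triangle and the quantum disc. Thus any deformation of the disc that is not an ellipse, however small and smooth, yields almost perfect Popescu--Rohrlich boxes. We also show that the $N$-th minimal and maximal tensor powers of every non-simplex cone of dimension $N$ are universal. As an application, the minimal and the maximal tensor product are the only symmetric, associative and functorial tensor products of cones.
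\end{abstract}

\section{Introduction}

General probabilistic theories replace the cone of positive semidefinite (psd) matrices by an arbitrary convex cone, in order to find out what is special about quantum theory \cite{Barrett}. De les Coves, van der Eyden and Netzer showed that much of the theory of operator systems survives this replacement \cite{DEN}. They also pointed to one feature that seems not to survive: the psd cone has a well-behaved tensor product between the minimal and the maximal one.

One sign of this good behavior is Tsirelson's bound \cite{Tsirelson}. However many quantum systems we combine, they never imitate the cone over a square. This is the system behind the Popescu--Rohrlich (PR) box \cite{PR}, whose existence would make communication complexity trivial \cite{vanDam}. So we ask:
\begin{quote}
Which cones can be composed without generating the square, or even every other cone?
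\end{quote}

To make the question independent of a composition rule, we use only what all rules have in common. A cone $C$ \emph{simulates} a cone $D$ if $D$ can be encoded linearly into separable states of copies of $C$, and decoded again by separable effects, with arbitrarily small error. We call $C$ \emph{universal} if it simulates every proper cone. Simplex cones and psd cones are not universal.

Our main finding is that universality is the rule, and that in the first nontrivial dimension the only exceptions are classical and quantum theory. We prove the following.
\begin{enumerate}
\item The square cone is universal. It simulates rational polyhedral cones without error (Theorem~\ref{thm:square}).
\item If $C$ has dimension $N$ and is not a simplex cone, then its $N$-th minimal and maximal tensor powers are universal (Theorem~\ref{thm:minmax}).
\item All polyhedral cones other than simplex cones are universal. In each dimension at least three, the universal cones are open and dense (Theorem~\ref{thm:generic}).
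\item A three-dimensional cone is universal unless its base is a triangle or an ellipse (Theorem~\ref{thm:three}).
\end{enumerate}
The last statement assumes no symmetry, smoothness or self-duality. It has no threshold either, since it rests on exact zeros and the geometry of plane cubics.

Let us compare with earlier work. Aubrun, Lami, Palazuelos and Pl\'avala proved Barker's conjecture that any two non-simplex cones admit an entangled tensor \cite{ALPP}. By $(ii)$, tensor powers of any two such cones reproduce \emph{every} entangled tensor in the limit (Corollary~\ref{cor:bell}). Brunner and Skrzypczyk distilled PR boxes from certain weakly nonlocal boxes \cite{BS}, and Janotta, Gogolin, Barrett and Brunner applied this to regular polygons with an even number of vertices \cite{JGBB}. Forster and Wolf showed that PR boxes generate all bipartite no-signalling boxes \cite{FW}. These three works use deterministic wirings, whereas we allow separable operations and postselection. In return, we reach all planar state spaces other than triangles and ellipses, and we simulate whole systems rather than finite tables of probabilities. Statement $(i)$ is a conic analogue of Kilian's theorem that oblivious transfer is complete for two-party computation \cite{Kilian}.

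Finally, Netzer constructed a self-dual functorial tensor product of cones, answering a question from \cite{DEN}; see \cite{Netzer}. To describe many systems consistently one also wants symmetry and associativity. We show that this leaves only the minimal and the maximal tensor product (Theorem~\ref{thm:two}).

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:theory} introduces simulation, proves that the square is universal and derives two criteria for universality. Section~\ref{sec:app} applies them. Section~\ref{sec:outlook} discusses what remains open, above all the classification in higher dimensions.

\section{Preliminaries}\label{sec:prelim}

Vector spaces are real and finite-dimensional. Cones are convex and proper, i.e.\ closed, sharp and with nonempty interior. A face is regarded as a cone in its span. We write $V'$, $E'$ and $C^\vee$ for the dual of a space, a map and a cone, and $\Pos(C,D)$ for the linear maps sending $C$ into $D$. Elements of $C$ are called states, and elements of $C^\vee$ effects.

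\subsection{Cones and tensor products}

The minimal tensor product $C\omin D$ is generated by the $x\otimes y$ with $x\in C$, $y\in D$, and its elements are called separable. The maximal tensor product is $C\omax D=(C^\vee\omin D^\vee)^\vee$. Both are symmetric, associative and functorial for positive maps. A product of interior points is an interior point of $C\omin D$. We identify $\Pos(C,D)=C^\vee\omax D$, so that the identity of $V$ becomes the maximally entangled state $m_V\in C^\vee\omax C$; see \cite{DEN}.

For a convex body $B\subseteq\R^{N-1}$ let $C_B=\{(t,x)\mid t\geqslant0,\ x\in tB\}$. Every cone is isomorphic to some $C_B$, and we call $B$ a base. Simplex cones are those whose base is a simplex.

\begin{example}[Square and disc]\quad
\begin{enumerate}
\item The \emph{square cone} is $\square=\{(t,a_1,a_2)\mid |a_1|,|a_2|\leqslant t\}$. It is generated by the vectors $(1,(-1)^{s_1},(-1)^{s_2})$ with $s_1,s_2\in\{0,1\}$. We think of two \emph{slots}, each holding a bit. The two effects $(t\pm a_i)/2$ read slot $i$, and their sum is $t$. No linear functional sees the parity $s_1+s_2$.
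\item The cone over a disc is isomorphic to the cone of real psd matrices of size two.
\end{enumerate}
\end{example}

We index the coordinates of $\R^3$ by $0,1,2$ and write $\Delta(\lambda,\mu)=\mathrm{diag}(1,\lambda,\mu)$.

\subsection{Useful tools}\label{ssec:tools}

We will use the following classical facts.
\begin{enumerate}
\item A cone is the closed conic hull of its exposed rays \cite[\S18]{Rock}.
\item A boundary point of a convex body is \emph{smooth} if it has a unique supporting hyperplane, which is then called a \emph{tangent}. Smooth points are dense in the boundary, and the body is the intersection of its tangent half-spaces \cite[\S18, \S25]{Rock}.
\item A polytope that is both simple and simplicial is a simplex or a polygon \cite[Chapter~0]{Ziegler}.
\item An irreducible complex plane cubic is smooth, nodal or cuspidal. Its dual curve is irreducible of degree $6$, $4$ or $3$, respectively \cite[Chapter~5]{Fischer}.
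\end{enumerate}

\section{Theory of simulation}\label{sec:theory}

We first define simulation and collect its formal properties (Section~\ref{ssec:links}). Then we prove that the square is universal (Section~\ref{ssec:square}), and explain how to extract a square from another cone (Section~\ref{ssec:criteria}). Throughout, $C\subseteq V$ has dimension at least two.

\subsection{Links and universal cones}\label{ssec:links}

\begin{definition}[Links, simulation and universality]
A \emph{$C$-link} on a cone $D$ is a map $R\circ E$ where, for some $k\geqslant1$,
$$E\in\Pos(D,C^{\omin k}),\qquad R\in\Pos(C^{\omax k},D).$$
Let $\Li_C(D)$ be the closure of the set of $C$-links on $D$. We say that $C$ \emph{simulates} $D$ if $\id\in\Li_C(D)$, and that $C$ is \emph{universal} if it simulates every cone.
\end{definition}

In words, the encoder $E$ prepares separable states, and the decoder $R$ pulls effects back to separable effects. Hence a link factors as $D\to K\to D$ through \emph{every} cone $K$ with $C^{\omin k}\subseteq K\subseteq C^{\omax k}$. Encoders and decoders between cones also appear in \cite{AMH}, with the opposite requirement that they may be arbitrarily entangled.

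We do not ask $E$ and $R$ to preserve normalization. After rescaling, they are operations that may report failure, and $RE$ is close to a positive multiple of the identity. This is the sense in which we allow postselection.

\begin{lemma}[Properties of links]\label{lem:links}\quad
\begin{enumerate}
\item If $T\in\Li_C(D)$, $E\in\Pos(G,D^{\omin l})$ and $R\in\Pos(D^{\omax l},G)$, then $R\,T^{\otimes l}E\in\Li_C(G)$. In particular, simulation is transitive.
\item $\Li_C(D)$ is closed under nonnegative linear combinations.
\item $C$ is universal if and only if $C^\vee$ is.
\item $C$ simulates each of its nonzero exposed faces.
\end{enumerate}
\end{lemma}

\begin{proof}
For $(i)$, if $T=R_0E_0$ is a link, then so is $(R\,R_0^{\otimes l})(E_0^{\otimes l}E)$, and we pass to limits.

For $(ii)$ take two links $R_iE_i$. By appending a state and an effect with pairing one, we can assume that they use the same $k$. Maximizing and minimizing a nonconstant affine function on a base yields $b_1,b_2\in C$ and $\beta_1,\beta_2\in C^\vee$ with $\beta_i(b_j)=\delta_{ij}$. The sum of the two links is then $(R_1\otimes\beta_1+R_2\otimes\beta_2)(E_1\otimes b_1+E_2\otimes b_2)$.

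For $(iii)$ note that $E'R'$ is a $C^\vee$-link on $D^\vee$ whenever $RE$ is a $C$-link on $D$.

For $(iv)$ let $F=C\cap\ker f$ with $f\in C^\vee$. Choose a projection $P$ onto the span of $F$, a relative interior point $e$ of $F$, and an interior point $u$ of $C^\vee$. Given $\varepsilon>0$, set
$$R(x)=Px+(\varepsilon u(x)+Lf(x))e.$$
On the compact base $\{x\in C\mid u(x)=1\}$ we have $Px+\varepsilon e\in F$ in a neighborhood of $F$, and $f$ is bounded away from zero outside this neighborhood. So $R\in\Pos(C,F)$ for large $L$. On the span of $F$ we have $R=\id+\varepsilon u(\cdot)e$, which tends to the identity.
\end{proof}

\begin{example}[Classical and quantum cones are not universal]\label{ex:psd}
Let $C$ be a cone of diagonal, real or complex psd matrices. We recall Tsirelson's argument \cite{Tsirelson}. For a $C$-link $T=RE$ on $\square$, let the matrices $\rho,\xi,\zeta$ be the images under $E$ of the standard basis, and let $u,g_1,g_2$ represent the coordinates of $R$ under the trace pairing. Separable matrices are psd, so there are Hermitian contractions $A_\pm,B_i$ with
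$$\xi\pm\zeta=\rho^{1/2}A_\pm\rho^{1/2},\qquad g_i=u^{1/2}B_iu^{1/2}.$$
With $M=u^{1/2}\rho^{1/2}$, the parallelogram law for the Hilbert--Schmidt norm gives
$$T_{11}+T_{22}=\tfrac12\langle B_1M,MA_++MA_-\rangle+\tfrac12\langle B_2M,MA_+-MA_-\rangle\leqslant\sqrt2\,\|M\|_2^2=\sqrt2\,T_{00}.$$
So $C$ does not simulate $\square$.
\end{example}

\subsection{The square is universal}\label{ssec:square}

Separable states of squares are distributions of bit strings, so we have to represent the points of a polyhedral cone by random bits. This can be done after passing to a finite cover of a system of equations, an idea we borrow from graph-cover decoding \cite{VK}. The joint distribution of the bits will not depend linearly on the point. We therefore use the squares to hide all correlations except those that do.

\begin{theorem}[Universality of the square]\label{thm:square}
The identity of every rational polyhedral cone is a $\square$-link. Moreover, $\square$ is universal.
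\end{theorem}

\begin{proof}
Let $D$ be rational polyhedral.

\emph{Step 1: a normal form.} We claim that $D$ is isomorphic to $W\cap\Rnn^X$, where $X$ is a finite set of variables, and $W$ is the span of this cone and is defined by constraints of the form
\begin{equation}\label{eq:con}
y_l=\sum_{i\in I}y_i\qquad(I\subseteq X,\ l\notin I).
\end{equation}
Call $I\cup\{l\}$ the support of the constraint. We also claim that the bipartite incidence graph of variables and constraints can be taken without cycles of length at most six.

Indeed, the facet functionals identify $D$ with a cone $\ker A\cap\Rnn^n$ that spans $\ker A$, where $A$ is an integer matrix. Write each row as $\sum_i\alpha_iy_i=\sum_i\beta_iy_i$ with nonnegative integers $\alpha_i,\beta_i$. Replace it by a new variable and two constraints. The first equates the new variable with a sum containing $\alpha_i$ fresh copies of each $y_i$, and the second does the same with $\beta_i$. Tie each copy $y'$ to its original by a chain $y'=y''$, $y''=y_i$ with a further fresh variable $y''$. Every cycle now runs through at least two chains, so it is longer than six.

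\emph{Step 2: a cover.} Let $p_1,\dots,p_m$ be nonzero integer vectors generating $D=W\cap\Rnn^X$, and let $M$ be an integer bounding their entries. Put $B_{j,v}=\{1,\dots,(p_j)_v\}\subseteq\{1,\dots,M\}$. Each $p_j$ solves each constraint $c$ of the form \eqref{eq:con}. So we can choose permutations $\pi_{j,c,v}\in S_M$, for $v$ in the support of $c$, such that
$$\pi_{j,c,l}^{-1}(B_{j,l})=\bigsqcup_{i\in I}\pi_{j,c,i}^{-1}(B_{j,i}).$$
Let $\Gamma=S_M^m$ and $\pi_{c,v}=(\pi_{j,c,v})_j\in\Gamma$. The \emph{lifted system} has the variables $\tilde X=X\times\Gamma$. For each $c$ and each $\gamma\in\Gamma$ it has the constraint obtained from $c$ by replacing every variable $v$ by $(v,\pi_{c,v}\gamma)$. For $j\leqslant m$ and $r\leqslant M$ define $b_{j,r}\in\{0,1\}^{\tilde X}$ by
$$b_{j,r}(v,\gamma)=1\ \Leftrightarrow\ \gamma_j(r)\in B_{j,v}.$$
Then $b_{j,r}$ solves the lifted system. Writing $\tilde y(v,\gamma)=y_v$ for $y\in\R^X$, we have
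\begin{equation}\label{eq:avg}
\sum_{r=1}^Mb_{j,r}=\tilde p_j.
\end{equation}

The lifted incidence graph covers the original one, so it has no cycles of length at most six either. Call two lifted variables \emph{compatible} if they lie in a common support, and call a set of pairwise compatible variables a \emph{clique}. Every clique with at least two elements lies in a single support. Indeed, if two of its elements lie in a support that misses a third, we obtain a cycle of length four or six.

\emph{Step 3: the encoder.} For each pair of distinct incompatible lifted variables take one square, and let each of the two variables own one of its slots. For each lifted variable take one more square, in which it owns one slot and the other slot has no owner. Let $k$ be the total number of squares. Given $b\in\{0,1\}^{\tilde X}$, fill all slots with uniformly random bits, conditioned on the slots of each $\alpha\in\tilde X$ having parity $b(\alpha)$. Let $\sigma(b)\in\square^{\omin k}$ be the expectation of the resulting product state.

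The coordinates of $(\R^3)^{\otimes k}$ are indexed by the sets $U$ of slots that contain at most one slot of each square. The $U$-coordinate of $\sigma(b)$ is the expectation of $(-1)^{\sum_{x\in U}s_x}$. It vanishes unless $U$ consists of precisely the slots owned by some set $Q\subseteq\tilde X$. In that case $Q$ is a clique, and the coordinate equals $(-1)^{\sum_{\alpha\in Q}b(\alpha)}$.

On $\{0,1\}$-solutions $b$ of the lifted system, this coordinate is an affine function of $b$. This is clear if $|Q|\leqslant1$. Otherwise $Q$ lies in a support $I\cup\{l\}$, on which $b$ is either zero or the indicator of $\{i,l\}$ for some $i\in I$, and these vectors are affinely independent. So there is a linear map $\Lambda$ with $\sigma(b)=\sigma(0)+\Lambda b$ for all $\{0,1\}$-solutions $b$. For $y\in W$ define
$$E(y)=u(y)\,\sigma(0)+\Lambda\tilde y,\qquad\text{where } u(y)=M\sum_{v\in X}y_v.$$
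By \eqref{eq:avg},
\begin{equation}\label{eq:enc}
E(p_j)=(u(p_j)-M)\,\sigma(0)+\sum_{r=1}^M\sigma(b_{j,r}).
\end{equation}
Since $u(p_j)\geqslant M$, we get $E\in\Pos(D,\square^{\omin k})$.

\emph{Step 4: the decoder.} The slots owned by a clique $Q$ lie in different squares. For $a\in\{0,1\}^Q$ we can therefore define a separable effect $\varphi_{Q,a}$ that reads all these slots, accepts if their parities are $a$, and applies $t$ to all other squares. On $\sigma(b)$ it has the value one if $b|_Q=a$, and zero otherwise. For $\alpha\in Q$ we have
$$\sum_aa(\alpha)\varphi_{Q,a}=\varphi_{\{\alpha\},1}=:\varphi_\alpha.$$
Let $\nu$ be the sum of all $\varphi_{Q,a}$, where $Q$ is the support of a lifted constraint and $a$ violates that constraint. For each lifted constraint we obtain $|\varphi_l-\sum_{i\in I}\varphi_i|\leqslant|X|\,\nu$ on $\square^{\omax k}$. Now set
$$R_0(z)_v=\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}\varphi_{(v,\gamma)}(z).$$
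For $z\in\square^{\omax k}$, the vector $R_0(z)$ is nonnegative and violates each original constraint by at most $|X|\,\nu(z)$. If $\Pi$ is a projection of $\R^X$ onto $W$, it follows that $\|R_0(z)-\Pi R_0(z)\|$ is at most a constant times $\nu(z)$. Let $e$ be an interior point of $D$ in $W$. Each coordinate is either positive at $e$ or zero on all of $W$. So for large $L$ the map
$$R(z)=\Pi R_0(z)+L\nu(z)e$$
belongs to $\Pos(\square^{\omax k},D)$. By \eqref{eq:avg} and \eqref{eq:enc} we have $\nu(E(p_j))=0$ and $R_0E(p_j)=p_j$. Thus $RE=\id$.

Finally, let $D$ be any cone, and let $S_\varepsilon$ be the linear map that shrinks a base by the factor $1-\varepsilon$ towards an interior point. There is a rational polyhedral cone between $S_\varepsilon(D)$ and $D$. Hence $S_\varepsilon$ is a $\square$-link on $D$, and $S_\varepsilon\to\id$.
\end{proof}

\subsection{Criteria for universality}\label{ssec:criteria}

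By Theorem~\ref{thm:square} and transitivity, $C$ is universal as soon as it simulates $\square$. We now show that a noisy square suffices. The code we use protects one bit by repetition and spreads the other as a parity, like one layer of Shor's code \cite{Shor}. Part $(i)$ is a version for links of the distillation result in \cite{BS}.

\begin{proposition}[Noisy squares]\label{prop:noise}
The cone $C$ is universal if some $T\in\Li_C(\square)$ satisfies one of the following conditions:
\begin{enumerate}
\item $T_{11}=T_{00}$ and $T_{22}>0$.
\item $T_{11},T_{22}>\frac{25}{27}T_{00}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Averaging $STS$ over the four maps $S=\Delta(\pm1,\pm1)$ gives the diagonal part of $T$. By Lemma~\ref{lem:links} we can thus assume $T=\Delta(\lambda,\mu)$ with $\lambda,\mu\in(0,1]$.

Let $k$ be odd. For signs $\alpha,\beta$, let $E(1,\alpha,\beta)$ be the average of $\bigotimes_{j=1}^k(1,\alpha_j,\beta)$ over all signs $\alpha_1,\dots,\alpha_k$ with product $\alpha$. Then
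$$E(1,\alpha,\beta)=(1,0,\beta)^{\otimes k}+\alpha\,(0,1,0)^{\otimes k}.$$
This is a function of $\beta$ plus a function of $\alpha$, so $E$ extends to a linear map in $\Pos(\square,\square^{\omin k})$. Let $R$ have the three coordinates
$$t^{\otimes k},\qquad a_1^{\otimes k},\qquad\sum_{s\in\{\pm1\}^k}\mathrm{sign}(s_1+\dots+s_k)\bigotimes_{j=1}^k\frac{t+s_ja_2}2.$$
The first coordinate plus or minus either of the others is a separable effect, so $R\in\Pos(\square^{\omax k},\square)$. We obtain
$$R\,T^{\otimes k}E=\Delta(\lambda^k,\mu_k)\in\Li_C(\square),$$
where $\mu_k$ is the expected majority of $k$ independent signs of mean $\mu$.

In case $(i)$ we have $\lambda=1$ and $\mu_k\to1$. In case $(ii)$ the error probabilities $p=(1-\lambda)/2$ and $q=(1-\mu)/2$ are below $1/27$. One step with $k=3$ turns them into at most $3p$ and $3q^2$. A second step with the two slots exchanged gives at most $27p^2$ and $9q^2$. Under iteration both errors tend to zero.
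\end{proof}

The next criterion is the one we will apply. It asks for two faces that can be perfectly distinguished and yet share a direction.

\begin{proposition}[Two faces with a common direction]\label{prop:faces}
Suppose that $w_0\pm\zeta$ and $w_1\pm\zeta$ lie in $C^{\omin k}$, where $\zeta\neq0$. Let $h_0,h_1\in(C^\vee)^{\omin k}$ satisfy $h_0(w_0)=h_1(w_1)=0$. If $h_0+h_1$ is strictly positive on $C^{\omax k}\setminus\{0\}$, then $C$ is universal.
\end{proposition}

\begin{proof}
Choose a functional $g$ with $g(\zeta)>0$. By strict positivity we can scale it so that $|g|\leqslant h_0+h_1$ on $C^{\omax k}$. Define
$$E(t,a_1,a_2)=t\,\frac{w_0+w_1}2+a_1\frac{w_0-w_1}2+a_2\zeta,\qquad R=(h_0+h_1,\ h_1-h_0,\ g).$$
Then $T=RE$ is a $C$-link on $\square$ with $T_{00}=T_{11}=\frac12(h_1(w_0)+h_0(w_1))$ and $T_{22}=g(\zeta)>0$. Now apply Proposition~\ref{prop:noise}$(i)$.
\end{proof}

Common directions are supplied by the determinant, because it does not depend on the basis.

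\begin{lemma}[The determinant as a common direction]\label{lem:det}
Let $x_1,\dots,x_N$ and $y_1,\dots,y_N$ be two bases of $V$ contained in $C$. There are $w_0,w_1$ and $\zeta\neq0$ with $w_0\pm\zeta,\,w_1\pm\zeta\in C^{\omin N}$, such that $f^{\otimes N}(w_0)=0$ whenever $f\in V'$ vanishes at some $x_i$, and $f^{\otimes N}(w_1)=0$ whenever $f$ vanishes at some $y_i$.
\end{lemma}

\begin{proof}
Antisymmetric tensors in $V^{\otimes N}$ form a line, so there is $c\neq0$ with
$$\zeta:=\sum_{\pi\in S_N}\mathrm{sgn}(\pi)\bigotimes_ix_{\pi(i)}=c\sum_{\pi\in S_N}\mathrm{sgn}(\pi)\bigotimes_iy_{\pi(i)}.$$
Take $w_0=\sum_\pi\bigotimes_ix_{\pi(i)}$ and $w_1=|c|\sum_\pi\bigotimes_iy_{\pi(i)}$.
\end{proof}

\section{Universal cones and applications}\label{sec:app}

We apply the criteria to minimal and maximal tensor powers, to polyhedral and generic cones, and to cones of dimension three. We then draw consequences for correlations and for tensor products.

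\subsection{Minimal and maximal tensor powers}

\begin{theorem}[Extreme composites are universal]\label{thm:minmax}
If $C$ has dimension $N$ and is not a simplex cone, then $C^{\omin N}$ and $C^{\omax N}$ are universal.
\end{theorem}

\begin{proof}
The exposed rays of $C$ span $V$, and there are more than $N$ of them. Choose $x_0,\dots,x_N$ on distinct exposed rays such that $x_1,\dots,x_N$ is a basis, and let $f_i\in C^\vee$ expose the ray of $x_i$. Apply Lemma~\ref{lem:det} to this basis and to a second basis in $C$ that contains $x_0$. Put
$$h_0=f_1^{\otimes N}+\dots+f_N^{\otimes N},\qquad h_1=f_0^{\otimes N}.$$
If $h_0+h_1$ vanished on a nonzero product state, each of the $N+1$ rays would contain one of its $N$ factors, which is impossible. So Proposition~\ref{prop:faces} applies to the cone $C^{\omin N}$ with $k=1$. Since $C^\vee$ is not a simplex cone either, duality gives the second claim.
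\end{proof}

In particular, every cone is an approximate retract of the cones of fully separable multi-qubit states, and also of the cones of block-positive operators. By Example~\ref{ex:psd}, this fails for the psd cones in between.

\subsection{Polyhedral and generic cones}

For most cones, no such tensor product in between can help.

\begin{theorem}[Most cones are universal]\label{thm:generic}\quad
\begin{enumerate}
\item Every polyhedral cone that is not a simplex cone is universal.
\item For $N\geqslant3$, the convex bodies $B\subseteq\R^{N-1}$ for which $C_B$ is universal form an open and dense set in the Hausdorff metric.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove $(i)$ by induction on the dimension. If some proper face of $C$ or $C^\vee$ is not a simplex cone, we conclude with Lemma~\ref{lem:links}. Otherwise the base is simple and simplicial, and hence a polygon with at least four edges. Take two disjoint edges, with relative interior points $w_0,w_1$ and exposing effects $h_0,h_1$. The two planes spanned by the edges meet in a line of $\R^3$. A small nonzero $\zeta$ on this line satisfies the assumptions of Proposition~\ref{prop:faces} with $k=1$.

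Density in $(ii)$ follows from $(i)$. For openness, let $C_B$ be universal, and choose a $C_B$-link $RE$ on $\square$, using $k$ copies, that satisfies the strict inequalities in Proposition~\ref{prop:noise}$(ii)$. Let $S_\varepsilon$ shrink by the factor $1-\varepsilon$ towards an interior point of $B$. For small $\varepsilon>0$, the map $R\,(S_\varepsilon^2)^{\otimes k}E$ still satisfies these inequalities. If $\tilde B$ is close enough to $B$, then $S_\varepsilon$ maps $C_B$ into $C_{\tilde B}$ and $C_{\tilde B}$ into $C_B$. So this map is a $C_{\tilde B}$-link.
\end{proof}

\subsection{Three-dimensional cones}

We now come to the classification. The idea is that Lemma~\ref{lem:det} forces a cone that is not universal to admit a cubic curve with six prescribed tangents. These are twelve conditions on a space of dimension ten.

\begin{lemma}[Cubic boundary]\label{lem:cubic}
Let $B\subseteq\R^2$ be a convex body that is not a polygon. If $C=C_B$ is not universal, then some nonzero cubic form vanishes on the boundary of $C$.
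\end{lemma}

\begin{proof}
We identify $B$ with $\{1\}\times B\subseteq\R^3$. It has infinitely many tangent lines, and these correspond to distinct extreme rays of $C^\vee$. A tangent $\ell$ meets $B$ in a point or a segment, and the relative interior points of $B\cap\ell$ are smooth. Say that a form \emph{touches} $\ell$ if its restriction to $\ell$ vanishes to order at least two at each point of $B\cap\ell$.

\emph{Step 1: any six tangents are touched by a common nonzero cubic.} Let $f_1,\dots,f_6\in C^\vee$ define distinct tangents $\ell_i$, and let $x_i$ be a relative interior point of $B\cap\ell_i$. Three distinct extreme rays of a three-dimensional cone are linearly independent. So we can apply Lemma~\ref{lem:det} to $C^\vee$ and the bases $f_1,f_2,f_3$ and $f_4,f_5,f_6$. Put
$$h_0=x_1^{\otimes3}+x_2^{\otimes3}+x_3^{\otimes3},\qquad h_1=x_4^{\otimes3}+x_5^{\otimes3}+x_6^{\otimes3}.$$
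As $C^\vee$ is not universal, Proposition~\ref{prop:faces} yields a nonzero $z\in(C^\vee)^{\omax3}$ with $z(x_i^{\otimes3})=0$ for all $i$.

The cubic $p(x)=z(x^{\otimes3})$ is nonnegative on $C$. It is positive at interior points $e$, because $e^{\otimes3}$ is interior to $C^{\omin3}$. For $x\in B\cap\ell_i$ we have $Lx_i-x\in C$ for large $L$, so $0\leqslant p(x)\leqslant L^3p(x_i)=0$. If $B\cap\ell_i$ is a segment, then $p$ vanishes on $\ell_i$. If it is the single smooth point $x_i$, then $p$ attains its minimum over $B$ there, so its derivative along $\ell_i$ is zero. In both cases $p$ touches $\ell_i$.

\emph{Step 2: four independent tangents.} For a set $S$ of tangents let $P_S$ be the space of cubics touching all of them. Suppose that $\dim P_S\leqslant2$ for some $S$ of size four. If no nonzero cubic touched all tangents, we could add at most two tangents to $S$ and reach the zero space, contradicting Step 1. So some nonzero cubic touches all tangents. It vanishes on $\partial B$, since smooth points are dense.

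\emph{Step 3: the remaining case.} Suppose now that $\dim P_S\geqslant3$ for all $S=\{\ell_1,\dots,\ell_4\}$. Choose relative interior points $x_i\in B\cap\ell_i$. As they are smooth and have distinct tangents, no three are collinear and $x_j\notin\ell_i$ for $j\neq i$. Let $m_{ij}$ be a linear form defining the line through $x_i$ and $x_j$, and put $q_1=m_{12}m_{34}$, $q_2=m_{13}m_{24}$. The cubics through the four points form a six-dimensional space, consisting of all $g_1q_1+g_2q_2$ with $g_1,g_2$ linear.

Let $v_i\in\R^2$ be the derivative of $(q_1,q_2)$ at $x_i$ along $\ell_i$. It is nonzero, since the differentials of $q_1$ and $q_2$ at $x_i$ are independent. Tangency at $x_i$ is the linear condition $x_i\otimes v_i$ on the pair $(g_1,g_2)$. Because $\dim P_S\geqslant3$, these four conditions are dependent. Up to scaling there is only one linear relation among the $x_i$, and all its coefficients are nonzero. Hence all $v_i$ are proportional, so a nonzero combination of $q_1$ and $q_2$ is tangent to $\ell_i$ at $x_i$ for all four $i$.

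The quadratic forms tangent at $x_1$ and $x_2$ are spanned by $f_1f_2$ and $m_{12}^2$, where $f_i$ defines $\ell_i$. Up to scaling, only one of them vanishes at $x_3$, and it is nondegenerate. Varying $\ell_4$ and $x_4$, we see that this conic contains $B\cap\ell$ for every tangent $\ell\neq\ell_1,\ell_2,\ell_3$. In particular, all these tangents meet $B$ in single points. Repeating the argument with $\ell_1,\ell_2,\ell_3$ chosen among them gives a conic through all smooth points, and thus through $\partial B$. We multiply its equation by a linear form.
\end{proof}

\begin{theorem}[Only the triangle and the disc]\label{thm:three}
A three-dimensional cone is universal if and only if its base is neither a triangle nor an ellipse.
\end{theorem}

\begin{proof}
Triangles and ellipses are covered by Example~\ref{ex:psd}, and other polygons by Theorem~\ref{thm:generic}. So let $C=C_B$ be neither universal nor polyhedral, and let $B^\vee$ be a base of $C^\vee$. By Lemma~\ref{lem:links}$(iii)$ and Lemma~\ref{lem:cubic}, both $\partial B$ and $\partial B^\vee$ lie on cubic curves.

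Since $B$ is not a polygon, the first cubic has a real irreducible component $Z$ of degree two or three that contains an arc of $\partial B$. Having infinitely many real points, $Z$ is irreducible over $\mathbb C$. The tangents along the arc give infinitely many points of $\partial B^\vee$ on the dual curve $Z^*$. So $Z^*$ is a component of the second cubic.

Suppose that $Z$ has degree three. Then $\partial B\subseteq Z$, and $\deg Z^*\leqslant3$ forces $Z$ to be cuspidal. The real locus of a cuspidal cubic is homeomorphic to a circle, so the simple closed curve $\partial B$ is all of it. But a cubic has a real point on the line at infinity, whereas $B$ is bounded. This is a contradiction.

So $Z$ is a nondegenerate conic, and $\partial B$ lies in the union of $Z$ and a line. If $\partial B\not\subseteq Z$, then $\partial B$ consists of an arc of $Z$ and a chord. The two ends of the chord are corners of $B$, so $B^\vee$ has two distinct edges. The second cubic would then contain two lines and the conic $Z^*$, which is impossible. Hence $\partial B\subseteq Z$, and $B$ is an ellipse.
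\end{proof}

\begin{example}[Consequences in higher dimensions]
A cone simulates the image of any positive projection. So Theorem~\ref{thm:three} applies to bodies that project onto one of their plane sections.
\begin{enumerate}
\item The cone over the unit ball of $\ell_p^n$, where $n\geqslant2$, is universal for every $p\neq2$.
\item The cone over a convex body of revolution in $\R^3$ is universal unless the body is an ellipsoid or a cone over a disc. This covers all small deformations of the Bloch ball that keep the rotations about one axis and are not ellipsoids.
\end{enumerate}
\end{example}

\subsection{Correlations and tensor products}

\begin{corollary}[All entangled tensors]\label{cor:bell}
Let $D,G$ be cones and $z\in D\omax G$.
\begin{enumerate}
\item If $C\subseteq V$ is universal, then $z$ is a limit of tensors $(R_1\otimes R_2)(m_V^{\otimes k})$ with $R_1\in\Pos((C^\vee)^{\omax k},D)$ and $R_2\in\Pos(C^{\omax k},G)$.
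\item If $C_1,C_2$ are not simplex cones, then $z$ is a limit of tensors $(R_1\otimes R_2)(w)$ with $w\in C_1^{\omax k}\omax C_2^{\omax l}$, $R_1\in\Pos(C_1^{\omax k},D)$ and $R_2\in\Pos(C_2^{\omax l},G)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For $(i)$ view $z$ as a positive map $D^\vee\to G$, and take $C$-links $RE\to\id$ on $D^\vee$. The tensor of $zRE$ is $(E'\otimes zR)(m_V^{\otimes k})$. For $(ii)$, Theorem~\ref{thm:minmax} gives maps $R_iE_i\to\id$ on $D$ and $G$ that factor through maximal powers of $C_1$ and $C_2$. Take $w=(E_1\otimes E_2)(z)$.
\end{proof}

The identity in $\square^\vee\omax\square$ is the PR box. So if $C$ is universal, two parties sharing copies of $m_V$ can approximate it with separable effects, after a local postselection that does not depend on their measurement settings. In the self-dual compact closed stems of \cite{DEN}, the tensor $m_V$ is always a state. If such a stem does not approximate PR boxes in this way, each of its three-dimensional proper intrinsic cones lies over a triangle or a disc.

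\begin{theorem}[Only two tensor products]\label{thm:two}
Suppose that every pair of cones is assigned a cone $C\boxtimes D$ between $C\omin D$ and $C\omax D$, in a way that is symmetric, associative and functorial for positive maps. Then $\boxtimes=\omin$ or $\boxtimes=\omax$. In particular, $\boxtimes$ is not self-dual.
\end{theorem}

\begin{proof}
Let $\delta\colon\R^3\to\R^3\otimes\R^3$ send each standard basis vector $e_i$ to $e_i\otimes e_i$. For planar convex bodies $B_1,B_2$ that are invariant under sign changes, define another such body by
$$C_{B_1\odot B_2}=\delta^{-1}(C_{B_1}\boxtimes C_{B_2}).$$
The average of $S\otimes S$ over $S=\Delta(\pm1,\pm1)$ is a positive projection onto the image of $\delta$, so $\delta$ has a positive left inverse. By functoriality, the same holds for $\delta\otimes\id$ and $\id\otimes\delta$. Both bracketings of $B_1\odot B_2\odot B_3$ therefore describe the diagonal tensors in $C_{B_1}\boxtimes C_{B_2}\boxtimes C_{B_3}$. Thus $\odot$ is associative and commutative.

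Projecting product states and product effects shows that $B_1\odot B_2$ contains all coordinatewise products of points of $B_1$ and $B_2$, and that the same holds for the polar bodies. For the square $Q=[-1,1]^2$ and its polar $Q^\circ$ this gives
$$Q\odot Q=Q,\qquad Q^\circ\odot Q^\circ=Q^\circ,\qquad Q^\circ\subseteq B:=Q^\circ\odot Q\subseteq Q.$$
Hence $Q\odot B=B=Q^\circ\odot B$. Also, $B$ has all symmetries of the square.

Let $\|\cdot\|$ be the norm with unit ball $B$, and let $\lambda>0$ be maximal with $(\lambda,\lambda)\in B$. The matrix $H=\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ maps $Q^\circ$ onto $Q$. Applying $(1\oplus H)\otimes(1\oplus H/\|H\|)$ to $\delta(1,\lambda,\lambda)\in C_{Q^\circ}\boxtimes C_B$ gives
$$\frac2{\|H\|}(\lambda,\lambda)\in Q\odot B=B.$$
So $\|H\|\geqslant2$. Now $H=(\id+J)\,\mathrm{diag}(1,-1)$, where $J$ is the rotation by a right angle. There is thus a unit vector $w$ with $\|w+Jw\|=2$. The segment from $w$ to $Jw$ and its three rotations lie on $\partial B$, so $B$ is a square. By its symmetries and $(1,0)\in\partial B$, we have $B=Q$ or $B=Q^\circ$.

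If $B=Q$, then $m_{\R^3}=\delta(1,1,1)\in\square^\vee\boxtimes\square$. Its $k$-th power lies in $(\square^\vee)^{\boxtimes k}\boxtimes\square^{\boxtimes k}$. Theorem~\ref{thm:square}, Corollary~\ref{cor:bell}$(i)$ and functoriality now give $\boxtimes=\omax$. If $B=Q^\circ$, consider the dual product $(C^\vee\boxtimes D^\vee)^\vee$. It satisfies the same assumptions, and its associated body is $B^\circ=Q$. So it is the maximal tensor product, and $\boxtimes=\omin$.
\end{proof}

\section{Conclusion and outlook}\label{sec:outlook}

We have seen that a typical cone simulates every other cone, whichever way its copies are composed. All other cones except simplex cones do so under the minimal and the maximal tensor product. In dimension three, the sole requirement of not being universal leaves exactly classical and quantum theory.

We have not obtained a classification in dimension four or higher. The triangle and the disc are the bases of the three-dimensional symmetric cones, so it is natural to ask whether every cone that is not symmetric is universal. Lemma~\ref{lem:det} still produces forms of degree $N$ with prescribed zeros, but for large $N$ there are too few conditions for the counting argument of Lemma~\ref{lem:cubic}. A positive answer would characterize Euclidean Jordan algebras by the absence of PR boxes alone.

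Our simulations also rely on postselection, and we have made no attempt to bound their success probability or the number of copies. It would be interesting to know which cones remain universal when encoders and decoders must preserve normalization.

\end{document}
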